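\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Everywhere regularity of diffusion systems]{A necessary and sufficient condition for everywhere regularity of nonlinear diffusion systems}
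\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider parabolic systems of the form
$$
u_t-\Div\big(a(x,t)\nabla[\nabla\Phi(u)]\big)=0,
$$
where $\Phi$ is smooth and uniformly convex and $a$ is bounded, measurable and elliptic. We determine all potentials $\Phi$ for which the De Giorgi--Nash theorem holds. Bounded weak solutions are H\"older continuous for every $a$ if and only if each convex invariant region of positive dimension can be exhausted by smaller ones. Otherwise there is a bounded solution in the plane, with scalar $a$, that becomes discontinuous in finite time. The condition holds for radial potentials and for the matrix equation $U_t=\Delta f(U)$. With three or more components it fails for an open dense set of potentials.
\end{abstract}

\maketitle
\noindent Mathematics Subject Classification (2020): 35K40 $\cdot$ 35K59 $\cdot$ 35B65 $\cdot$ 35B50 $\cdot$ 35B44
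\tableofcontents

\section{Introduction}

By the theorem of De Giorgi and Nash, solutions of a \emph{scalar} parabolic equation in divergence form are H\"older continuous, however rough the coefficients are. For \emph{systems} one has in general only partial regularity \cite{GS}. Singularities can form from smooth data \cite{SJ}, even in the plane \cite{Mo}. A basic problem is therefore to find the structures that restore everywhere regularity.

Several sufficient conditions are known. They include Uhlenbeck's \cite{Uh}, the strong coupling of Wiegner \cite{Wi} and Le \cite{Le}, and the splitting conditions of Bul\'\i\v{c}ek and Frehse \cite{BF}. Very recently Bai, Guo and Zhou \cite{BGZ} obtained global regularity for the two-species Shigesada--Kawasaki--Teramoto system, using characteristic curves and supporting lines in the state plane. For broader classes of cross-diffusion systems with an entropy structure, partial regularity is known \cite{BRZ}.

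Our starting point is the work of Trokhimtchouk \cite{Tr} on the \textbf{diffusion system} $u_t=\Delta[\nabla\Phi(u)]$. He proved that bounded weak solutions are everywhere H\"older continuous when $\Phi$ is radial. His proof rests on an \emph{entropy}, a function of $u$ that is a subsolution of a scalar equation, and he suggested that entropies are the real source of everywhere regularity. This leaves two questions: which other potentials are regular, and is something like an entropy necessary?

We answer both in the generality of the De Giorgi--Nash theorem, that is, for
\begin{equation}\label{eq:main}
u^i_t=\partial_\alpha\big(a_{\alpha\beta}(x,t)\,\partial_\beta F^i(u)\big),\qquad i=1,\dots,N,\quad x\in\R^n.
\end{equation}
Throughout, $\Phi\in C^\infty(\R^N)$ and
$$
F=\nabla\Phi,\qquad A=D^2\Phi,\qquad \lambda I\le A\le\Lambda I,\quad\lambda>0.
$$
The matrix $a$ is measurable and need not be symmetric. It satisfies $a\xi\cdot\xi\ge\kappa|\xi|^2$ and $|a|\le1/\kappa$ for some $\kappa>0$.

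Let $K\subset\R^N$ be nonempty, closed and convex, and let $N_K(z)$ be its cone of outer normals at $z$. We call $K$ an \textbf{invariant region} if
\begin{equation}\label{eq:inv}
\nu\cdot\big(F(p)-F(z)\big)\le0\qquad\text{for all }p,z\in K,\ \nu\in N_K(z).
\end{equation}
This is a nonsmooth form of the condition of Chueh, Conley and Smoller \cite{CCS} that normals be eigenvectors of the diffusion matrix. The set $K$ may be unbounded or have empty interior. Points and $\R^N$ are always invariant. We say that $\Phi$ satisfies the \textbf{exhaustion condition} if
\begin{quote}
for every invariant region $K$ with $\dim K\ge1$, each compact subset of the relative interior of $K$ lies in an invariant region $K'\subsetneq K$.
\end{quote}

\begin{theorem}[Main theorem]\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item For every $n$ and every $a$, bounded weak solutions of \eqref{eq:main} are locally H\"older continuous.
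\item For $n=2$ and every scalar $a$, bounded weak solutions of \eqref{eq:main} are continuous.
\item $\Phi$ satisfies the exhaustion condition.
\end{enumerate}
\end{theorem}

The condition involves no differential equation and is often easy to test. The first corollary contains the radial case, for which one takes $\eta=\Phi$. Its part (b) seems to be new even for $a=I$.

\begin{corollary}[Regular systems]\label{cor:yes}
The assertions of Theorem \ref{thm:main} hold in these cases.
\begin{enumerate}
\item[(a)] There is a smooth $\eta$ with $D^2\eta>0$ and $\eta\to\infty$ at infinity, such that $A\nabla\eta$ is everywhere parallel to $\nabla\eta$.
\item[(b)] $\Phi(Z)=\tr\phi(Z)$ on real symmetric or Hermitian matrices, with $\phi$ smooth and $\lambda\le\phi''\le\Lambda$. The system is then $U_t=\Div(a\nabla\phi'(U))$.
\end{enumerate}
\end{corollary}

The second shows that a local form of an entropy is necessary, and that regularity is exceptional.

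\begin{corollary}[Obstructions]\label{cor:no}\leavevmode
\begin{enumerate}
\item[(a)] Suppose the assertions of Theorem \ref{thm:main} hold, and let $\Omega$ be the set where $A$ has simple eigenvalues. Near each point of a dense open subset of $\Omega$ there is a smooth function with locally convex level surfaces whose gradient is a nonzero eigenvector of $A$.
\item[(b)] Let $N\ge3$. The assertions fail if at one point $A$ has simple eigenvalues and its eigenvectors satisfy $D^3\Phi(e_i,e_j,e_k)\ne0$ for all distinct $i,j,k$. In particular they fail for an open dense set of potentials in $C^\infty_{loc}$.
\item[(c)] Let $N=2$. The assertions fail if $\Phi(z)=\frac12|z|^2+\frac13\operatorname{Re}z^3$ near $0\in\mathbb C$.
\end{enumerate}
\end{corollary}

Our singular solutions use the freedom to vary $a$. When the exhaustion condition fails, we make no claim about $a=I$ in dimensions $n\ge3$.

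For sufficiency we follow the familiar route through a Liouville theorem. The main step is a strong maximum principle for arbitrary invariant regions. For diagonal systems such principles are due to Weinberger \cite{We}, Wang \cite{Wa} and Evans \cite{Ev}. The plan of first proving that a rank is constant, and then that a bundle is parallel, is Hamilton's \cite{Ha}. Here the system is strongly coupled. Moreover, blow-up limits need not solve \eqref{eq:main}, because the coefficients homogenize differently for different eigenvalues of $A$.

For necessity we treat $a$ as a control and show that the reachable states fill an invariant region. If exhaustion fails, some configuration can therefore rebuild itself at a smaller scale, with room to spare. Blow-up by self-replication appears in a different setting in Tao's work \cite{Ta}. The use of thin conductors to link distant regions is known from homogenization \cite{CS}.

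We write $X=(x,t)$ and $Q_r(X)=B_r(x)\times(t-r^2,t)$, and put $Q=Q_1(0)$. H\"older norms refer to the parabolic distance. Weak solutions lie locally in $V=L^\infty_tL^2_x\cap L^2_tH^1_x$. The mean of $u$ over $Q_r(X)$ is $u_{X,r}$, and
$$
E(X,r)=\frac1{|Q_r|}\iint_{Q_r(X)}|u-u_{X,r}|^2 .
$$
For a closed convex set $K$, the nearest point projection is $\pi$, the closed tangent cone is $T_K(z)$, and
$$
W_K(z)=T_K(z)\cap(-T_K(z))=N_K(z)^\perp .
$$

\section{Partial regularity and limits of solutions}

We first collect the known results that we use. Since $A$ is symmetric, the system \eqref{eq:main} is strongly parabolic. By \cite{GS} there is $p>2$ such that its solutions satisfy
\begin{equation}\label{eq:cacc}
\iint_{Q_{r/2}}|\nabla u|^2\le Cr^nE(X,r),\qquad
\Big(\frac1{|Q_r|}\iint_{Q_{r/4}}|\nabla u|^p\Big)^{2/p}\le\frac C{|Q_r|}\iint_{Q_r}|\nabla u|^2 .
\end{equation}
Whenever $u_t=\Div J$, we have the Poincar\'e inequality
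\begin{equation}\label{eq:poin}
E(X,r)\le Cr^{-n}\iint_{Q_r(X)}\big(|\nabla u|^2+|J|^2\big).
\end{equation}

\begin{theorem}[$G$-compactness \cite{ZKO,Pa}]\label{thm:G}
Let $b_j$ be uniformly bounded and uniformly elliptic $n\times n$ matrix fields on a cylinder. A subsequence has a $G$-limit $b$, whose bounds and ellipticity depend only on those of the $b_j$. It has this property on every subcylinder: if scalar functions $w_j$ converge to $w$ weakly in $L^2H^1$, and $\partial_tw_j-\Div(b_j\nabla w_j)$ is a fixed element of $L^2H^{-1}$, then $b_j\nabla w_j\rightharpoonup b\nabla w$ in $L^2$.
\end{theorem}

Fix ellipticity bounds wide enough to include all the matrices $\mu a$ with $\lambda/2\le\mu\le2\Lambda$, and their $G$-limits. Call $b$ \emph{admissible} if it obeys these bounds. We need two facts about the scalar equation $v_t=\Div(b\nabla v)$ with admissible $b$.

The first is the De Giorgi--Nash estimate, in the interior and at the boundary \cite[Chapter VI]{Li}. Combined with the Caccioppoli and Poincar\'e inequalities, it gives $\gamma=\gamma(n,\kappa,\lambda,\Lambda)\in(0,\frac12)$ with
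\begin{equation}\label{eq:DGN}
\iint_{Q_\sigma(X)\cap Q}|\nabla v|^2\le C\Big(\frac\sigma\rho\Big)^{n+4\gamma}\iint_{Q_\rho(X)\cap Q}|\nabla v|^2,\qquad\sigma\le\rho\le1 .
\end{equation}
Here $v$ is a solution in $Q_\rho(X)\cap Q$ that vanishes on the part of the parabolic boundary of $Q$ inside $Q_\rho(X)$. The second fact concerns the Green function of $Q$ representing the value at the origin. On each compact subset of $Q$ it has a positive lower bound independent of $b$ \cite{Ar}.

The next lemma is the criterion of \cite{GS}, with \eqref{eq:DGN} replacing the estimates for constant coefficients.

\begin{lemma}[Local regularity]\label{lem:eps}
For every $M$ there are $\eps_0>0$ and $C$ with the following property. If $u$ solves \eqref{eq:main} in $Q_r(X)$, $|u|\le M$ and $E(X,r)<\eps_0$, then
$$
\rho^{-n}\iint_{Q_\rho(Y)}|\nabla u|^2\le C(\rho/r)^{2\gamma}\qquad\text{for }Y\in\overline{Q_{r/4}(X)},\ \rho\le r/4 ,
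$$
and the $C^\gamma$ seminorm of $u$ on $Q_{r/8}(X)$ is at most $Cr^{-\gamma}$.
\end{lemma}

\begin{proof}
Call the left side $\psi(\rho)$. By \eqref{eq:cacc}, $\psi(r/4)\le C\eps_0$. In $Q_{\rho/4}(Y)$ compare $u$ with the solution of $v_t=\Div(aA(u_{Y,\rho})\nabla v)$ that has the same parabolic boundary values. This system decouples in an eigenbasis of $A(u_{Y,\rho})$, so $v$ satisfies the interior form of \eqref{eq:DGN}. The energy estimate, H\"older's inequality, \eqref{eq:cacc} and \eqref{eq:poin} give
$$
\iint_{Q_{\rho/4}}|\nabla(u-v)|^2\le C\iint_{Q_{\rho/4}}|A(u)-A(u_{Y,\rho})|^2|\nabla u|^2\le C\rho^n\psi(\rho)^{2-2/p}.
$$
Hence $\psi(\theta\rho)\le C\big(\theta^{4\gamma}+\theta^{-n}\psi(\rho)^{1-2/p}\big)\psi(\rho)$ for $\theta\le1/4$. Choose $\theta$ and then $\eps_0$ so that the factor is at most $\theta^{2\gamma}$, and iterate. The H\"older bound follows from \eqref{eq:poin} and Campanato's criterion.
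\end{proof}

We also need a linear estimate. Let $\cM$ be the Morrey space on $Q$ with norm
$$
\norm f_\cM^2=\sup_{X,\rho}\rho^{-n-2\gamma}\iint_{Q_\rho(X)\cap Q}|f|^2 .
$$
Let $\cY$ be the space of functions that vanish on the parabolic boundary of $Q$, with norm $\norm w_{C^\gamma}+\norm{\nabla w}_\cM$. Put $q=2(n+2)$, so that $L^q\subset\cM$. A coefficient tensor $\bA^0$ is \emph{decoupled} if, in some fixed orthonormal basis, it acts on each component by an admissible matrix.

\begin{lemma}[Linear estimate]\label{lem:lin}
Let $\bA^0$ be decoupled and let $\eps=\norm{\bA-\bA^0}_\infty+\norm\bB_\cM$ be sufficiently small. For $f\in\cM$ and $\phi\in L^q$ the system
$$
w_t=\Div(\bA\nabla w+\bB w+f)+\phi
$$
has a unique solution $w\in\cY$. If $w^0$ is the solution for $\bA=\bA^0$ and $\bB=0$, then
$$
\norm w_\cY\le C(\norm f_\cM+\norm\phi_q),\qquad \norm{w-w^0}_\cY\le C\eps(\norm f_\cM+\norm\phi_q).
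$$
\end{lemma}

\begin{proof}
Integrating $\phi$ in $x_1$, we absorb it into $f$. On $Q_\rho(X)\cap Q$ compare the energy solution $w^0$ with the solution of the homogeneous system that has the same boundary values. By \eqref{eq:DGN}, the function $\psi(\rho)=\iint_{Q_\rho(X)\cap Q}|\nabla w^0|^2$ satisfies
$$
\psi(\sigma)\le C(\sigma/\rho)^{n+4\gamma}\psi(\rho)+C\rho^{n+2\gamma}\norm f_\cM^2 .
$$
Iteration and the Poincar\'e inequality give $\norm{w^0}_\cY\le C\norm f_\cM$. Since $\norm{(\bA-\bA^0)\nabla w+\bB w}_\cM\le\eps\norm w_\cY$, a Neumann series gives the rest.
\end{proof}

Finally we identify the system satisfied by limits of solutions. Functions of a symmetric matrix are defined by the spectral theorem.

\begin{lemma}[Limit systems]\label{lem:lim}
Let $u_j$ solve \eqref{eq:main} in $Q$ with coefficients $a_j$ and a common $\kappa$. Suppose that the $u_j$ are bounded in $L^2H^1$ and converge uniformly to $u\in C(\overline Q)$. Then
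\begin{equation}\label{eq:lim}
u_t=\partial_\alpha\big(\bA_{\alpha\beta}(X,u)\partial_\beta u\big),\qquad \bA_{\alpha\beta}(X,z)=g_{\alpha\beta}(X,A(z)),
\end{equation}
where each $g(\cdot,\mu)$ is admissible and $\mu\mapsto g(\cdot,\mu)$ is real analytic from $(\lambda/2,2\Lambda)$ to $L^\infty(Q)$.
\end{lemma}

\begin{proof}
Let $\cE=\{w\in L^2H^1_0:\ w_t\in L^2H^{-1},\ w(\cdot,-1)=0\}$. Let $\Sigma_j(\mu):L^2H^{-1}\to\cE$ be the inverse of $\partial_t-\Div(\mu a_j\nabla)$, and put $\Psi_j(\mu)=\mu a_j\nabla\Sigma_j(\mu)$. By a Neumann series, these operators are holomorphic and uniformly bounded in a complex neighborhood of $[\lambda/2,2\Lambda]$. By Montel's theorem a subsequence converges in the weak operator topology to holomorphic families $\Sigma$ and $\Psi$.

For real $\mu$, any subsequential $G$-limit $g(\cdot,\mu)$ of $\mu a_j$ has $\Sigma(\mu)$ as its solution operator. Hence $\Sigma(\mu)$ is invertible and
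$$
g(\cdot,\mu)\nabla=\Psi(\mu)\Sigma(\mu)^{-1}:\cE\to L^2 .
$$
For a bounded matrix field $h$, the norm of $h\nabla:\cE\to L^2$ is comparable to $\norm h_\infty$. To see this, test with parabolic rescalings, about a Lebesgue point, of a fixed function $\partial_1\psi$ with $0\ne\psi\in C_c^\infty$. It follows that the $G$-limit is unique and is analytic in $\mu$ with values in $L^\infty$.

Let $J$ be a weak limit of $a_j\nabla F(u_j)$, so that $u_t=\Div J$. Given $\eps>0$, cover almost all of $Q$ by disjoint cylinders $Q'$ on each of which $A(u)$ is within $\eps$ of one of its values $B$. Let $v_j$ solve $v_t=\Div(a_jB\nabla v)$ in $Q'$ with the parabolic boundary values of $u_j$. For large $j$,
$$
\norm{\nabla(v_j-u_j)}_{L^2(Q')}\le C\eps\norm{\nabla u_j}_{L^2(Q')} .
$$
The system for $v_j$ decouples. So along a subsequence $v_j\rightharpoonup v$ and $a_jB\nabla v_j\rightharpoonup g(X,B)\nabla v$. Therefore
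$$
\iint_{Q'}|J-g(X,A(u))\nabla u|^2\le C\eps^2\liminf_j\iint_{Q'}|\nabla u_j|^2 .
$$
Sum over $Q'$ and let $\eps\to0$.
\end{proof}

By Cauchy's formula, $\bA(X,z)$ is smooth in $z$, with local bounds that are uniform in $X$. For each fixed $z$ the tensor $\bA(\cdot,z)$ is decoupled.

\section{Invariant regions}

Condition \eqref{eq:inv} says that $F(p)-F(z)\in T_K(z)$. By Nagumo's theorem, it holds exactly when the forward flow of
\begin{equation}\label{eq:ode}
\dot y=F(p)-F(y)
\end{equation}
preserves $K$ for every $p\in K$. Thus nonempty intersections of invariant regions are invariant, and every nonempty set $S$ lies in a smallest invariant region $[S]$. Since points are invariant, the exhaustion condition is equivalent to
\begin{equation}\label{eq:exh}
\text{every compact $S$ with at least two points meets the relative boundary of $[S]$.}
\end{equation}

Exposed faces of invariant regions are invariant. Indeed, if $p$ maximizes $\nu\cdot z$ over $K$, then \eqref{eq:inv} shows that $\nu\cdot y$ is nondecreasing along \eqref{eq:ode}.

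\begin{lemma}[Structure of invariant regions]\label{lem:geo}
Let $K$ be an invariant region and let $z\in K$.
\begin{enumerate}
\item[(a)] $A(z)$ maps each of $T_K(z)$, $N_K(z)$ and $W_K(z)$ into itself.
\item[(b)] For almost every $y\in\R^N$, the matrix $\Pi=D\pi(y)$ is symmetric, satisfies $0\le\Pi\le I$, and commutes with $A(\pi(y))$.
\item[(c)] If $\nu\perp W_K(z)$ and $e,\xi\in W_K(z)$, then at $z$
\begin{equation}\label{eq:sym}
D^3\Phi(\nu,Ae,\xi)=D^3\Phi(\nu,e,A\xi).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $p\to z$ along a segment in \eqref{eq:inv}. This gives $\nu\cdot A(z)\xi\le0$ for $\nu\in N_K(z)$ and $\xi\in T_K(z)$. The claim follows because $A$ is symmetric.

(b) The map $\pi$ is $1$-Lipschitz and is the gradient of a convex function, which gives the first two claims. Put $e(y)=y-\pi(y)\in N_K(\pi(y))$. By \eqref{eq:inv}, the function $y'\mapsto e(y)\cdot F(\pi(y'))$ is largest at $y'=y$. So the form $\sum e^i\,d(F^i\circ\pi)$ vanishes almost everywhere, and hence so does $\sum de^i\wedge d(F^i\circ\pi)$. This says that $(I-\Pi)A\Pi$ is symmetric, that is, $A\Pi=\Pi A$.

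(c) Let $L$ be the linear space parallel to $K$. If $\nu\perp L$, then $\nu\cdot F$ is constant on $K$, so $D^3\Phi(\nu,\cdot,\cdot)=0$ on $L\times L$. Also $A$ preserves $L$ at points of $K$. Restricting $\Phi$ to the affine hull of $K$, we may therefore assume that $K$ has interior points and that $z\in\partial K$.

At a boundary point with a unique unit normal $\nu$, part (a) gives $A\nu=\mu\nu$. By Alexandrov's theorem, at almost every boundary point $\nu$ is differentiable relative to the set of such points. Its derivative $\Theta$ is a symmetric nonnegative operator on $\nu^\perp$. We call these \emph{Alexandrov points}. Differentiating $A\nu=\mu\nu$ at one of them, we get
$$
D^3\Phi(\nu,e,\xi)=\Theta e\cdot(\mu-A)\xi,\qquad e,\xi\perp\nu .
$$
The left side is symmetric in $e$ and $\xi$. So $\Theta$ commutes with $A$ on $\nu^\perp$, and \eqref{eq:sym} holds for $e,\xi\perp\nu$. This property passes to limits. Finally, limits of normals at Alexandrov points generate the cone $N_K(z)$. This is the fact that the subdifferential of a convex function is the convex hull of the limits of its gradients taken outside any null set \cite[Theorem 2.5.1]{Cl}.
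\end{proof}

We will also use a simple observation. If a Sobolev function $v$ takes values in $K$, then
\begin{equation}\label{eq:tan}
\partial_\alpha v\in W_K(v)\quad\text{almost everywhere},
\end{equation}
because both $\partial_\alpha v$ and $-\partial_\alpha v$ are limits of difference quotients that lie in $T_K(v)$.

\section{The key lemma}

In this section $u$ solves \eqref{eq:lim} in a cylinder $Q_R(X_0)$ and takes values in an invariant region $K$. We assume that, after rescaling to $Q$, we have $u\in C^\gamma(\overline Q)$ and $\nabla u\in\cM$. We write $W(X)=W_K(u(X))$.

We will not estimate the distance from $u$ to $\partial K$. Instead we study the linearized system
\begin{equation}\label{eq:linz}
w_t=\Div J(w)+\phi,\qquad J_\alpha(w)=\bA_{\alpha\beta}(X,u)\partial_\beta w+D_z\bA_{\alpha\beta}(X,u)[w]\,\partial_\beta u .
\end{equation}
Take a subcylinder of radius $r$, rescale it to $Q$, and let $z_1$ be a value of $u$ there. Then
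$$
\norm{u-z_1}_\infty+\norm{\nabla u}_\cM\le Cr^\gamma .
$$
For small $r$, Lemma \ref{lem:lin} applies to \eqref{eq:linz} with $\bA^0=\bA(\cdot,z_1)$ and $\eps\le Cr^\gamma$. We denote the solution by $\cS\phi$.

\begin{lemma}[Tangent cones are preserved]\label{lem:cone}
Let $r$ be small and let $\phi$ be bounded. If $\phi\in T_K(u)$ almost everywhere, then $\cS\phi\in T_K(u)$ on $\overline Q$. Consequently, if $\phi\in W$ almost everywhere, then $\cS\phi\in W$ on $\overline Q$.
\end{lemma}

\begin{proof}
The functions $j(\pi(u+\phi/j)-u)$ converge to $\phi$ boundedly almost everywhere, hence in $L^q$. So it suffices to treat $\phi=p-u$, where $p$ is a bounded function with values in $K$. For small $s>0$, the implicit function theorem in $\cY$ gives a solution of
$$
U_t=\Div(\bA(X,U)\nabla U)+s(p-U)
$$
with $U-u=s\,\cS\phi+o(s)$ in $\cY$. It is enough to show that $U$ takes values in $K$.

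Put $e=U-\pi(U)$, which vanishes on the parabolic boundary. Mollify $\pi$, apply the chain rule and take a weak$^*$ limit. By Lemma \ref{lem:geo}(b) we get $\nabla e=H\nabla U$, where $H$ is symmetric, $0\le H\le I$, and $H$ commutes with $A(\pi(U))$. Omitting the argument $X$, we have
$$
\nabla e\cdot\bA(\pi(U))\nabla U=H^{1/2}\nabla U\cdot\bA(\pi(U))H^{1/2}\nabla U\ge c|\nabla e|^2 .
$$
Moreover $e\cdot\bA(\pi(U))\nabla(\pi(U))=0$, by \eqref{eq:tan} and Lemma \ref{lem:geo}(a). Since $|\bA(U)-\bA(\pi(U))|\le C|e|$, we conclude that
$$
\nabla e\cdot\bA(U)\nabla U\ge c|\nabla e|^2-C|e||\nabla e||\nabla U|,\qquad
|e\cdot\bA(U)\nabla U|\le C|e|\big(|\nabla e|+|e||\nabla U|\big).
$$

Let $\eta(z)=\frac12|z-\pi(z)|^2(1+L|z-z_1|^2)$ with $L\ge1$, so that
$$
D\eta(U)=(1+L|U-z_1|^2)e+L|e|^2(U-z_1).
$$
If $L|U-z_1|\le1$, the two inequalities give
$$
\nabla(D\eta(U))\cdot\bA(U)\nabla U\ge c|\nabla e|^2+cL|e|^2|\nabla U|^2-C|e||\nabla U|\big(|\nabla e|+|e||\nabla U|\big),
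$$
with $c$ and $C$ independent of $L$. Fix $L$ so that the right side is nonnegative. Then $L|U-z_1|\le1$ does hold when $r$ and $s$ are small. Also $e\cdot(p-U)\le0$, so $D\eta(U)\cdot(p-U)\le C\eta(U)$. Testing with $D\eta(U)$ gives $\frac d{dt}\int\eta(U)\le C\int\eta(U)$. Hence $e=0$.
\end{proof}

\begin{lemma}[Key Lemma]\label{lem:key}
Suppose that $\dim W(X)\ge m:=\dim W(X_0)$ for all $X\in Q_R(X_0)$. Then for some $r_0>0$ we have $u-u(X_0)\in W(X_0)$ in the paraboloid
$$
\cP=\{(x,t):\ |x-x_0|^2<t_0-t<r_0^2\}.
$$
\end{lemma}

\begin{proof}
We first show that $W$ has constant dimension. Then we derive an equation for $W$, and finally we show that this equation forces $W$ to be constant. We decrease $r_0$ as needed.

\medskip\noindent\emph{Step 1: $\dim W=m$ almost everywhere in $\cP$.}
Rescale a small cylinder $Q_r(X)$ to $Q$. By Lemma \ref{lem:lin} there is a matrix field $G\in L^{q'}$ with
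$$
(\cS\phi)(0)=\iint_QG\phi,\qquad\norm{G-G^0}_{q'}\le Cr^\gamma .
$$
Here $G^0$ is diagonal in an eigenbasis of $A(z_1)$, and its entries are scalar Green functions. By their lower bound, $G$ is invertible on all but a fraction $O(r^\gamma)$ of the set which, in the original variables, is
$$
D_r(X)=B_{r/2}(x)\times[t-r^2/2,\,t-r^2/32].
$$
Apply Lemma \ref{lem:cone} to the projection onto $W$ of a constant vector, multiplied by an arbitrary characteristic function. We find that
\begin{equation}\label{eq:GW}
G(Y)W(Y)\subset W(X)\quad\text{for almost every }Y.
\end{equation}
Let $Z=\{\dim W=m\}$. If $X\in Z$, it follows that $Z$ fills all but a fraction $O(r^\gamma)$ of $D_r(X)$.

Now let $(y,s)\in\cP$, and put
$$
\rho_j=2^{-j}(t_0-s)^{1/2},\qquad\Omega_j=B_{\rho_j}(y)\times[s+\rho_j^2,\,s+2\rho_j^2].
$$
We have $X_0\in\Omega_0\cap Z$, and $\Omega_{j+1}\subset D_{4\rho_j}(X)$ for every $X\in\Omega_j$. By induction, $Z$ fills at least half of $\Omega_j$ for each $j\ge1$. So $(y,s)$ is not a parabolic density point of the complement of $Z$. This proves the claim.

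\medskip\noindent\emph{Step 2: an equation for $W$.}
Take $X=X_0$ above. The vectors $(\cS\phi)(X_0)$, with $\phi\in W$ bounded, form a linear space that contains $G(Y)W(Y)$ for almost every $Y$. This space is therefore all of $W(X_0)$. So there are solutions $w_1,\dots,w_m\in W$ of \eqref{eq:linz}, with bounded sources, that are linearly independent at $X_0$.

Choose orthonormal coordinates $z=(z',z'')$ in which $W(X_0)=\{z''=0\}$ and $A(u(X_0))$ is diagonal. Near $X_0$ the $w_i$ span the graph $\{z''=P(X)z'\}$, where $P$ is a smooth function of the $w_i$. Thus
$$
P(X_0)=0,\qquad P\in C^\gamma,\qquad\nabla P\in\cM,\qquad P_t\in\Div L^2+L^1 .
$$
By Step 1 this graph equals $W$ almost everywhere in $\cP$. Put $\iota z'=(z',Pz')$ and $\Gamma z=z''-Pz'$. Products of elements of $\Div L^2+L^1$ with continuous functions in $L^2H^1$ are defined by the Leibniz rule. We claim that for every cylinder $Q'\subset\cP$ and every $\varphi\in C_c^\infty(Q';\R^m)$,
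\begin{equation}\label{eq:P}
P_t\varphi=\Gamma\Div J(\iota\varphi).
\end{equation}

Rescale $Q'$ to $Q$, and let $w=\cS(\iota\psi)$ with $\psi$ bounded. By Lemma \ref{lem:cone}, $w=\iota w'$. Apply $\Gamma$ to \eqref{eq:linz}. Since $\Gamma\iota=0$ and $\Gamma w_t=P_tw'$, we obtain \eqref{eq:P} with $w'$ in place of $\varphi$. The first $m$ equations of \eqref{eq:linz} read
\begin{equation}\label{eq:proj}
w'_t=\Div\big(J(\iota w')'\big)+\psi .
\end{equation}
Lemma \ref{lem:lin} applies to this system, because $\norm P_\infty+\norm{\nabla P}_\cM\le Cr_0^\gamma$.

The given $\varphi$ solves \eqref{eq:proj} with a source $\Div f$, where $f\in\cM$. Let $f_j$ be mollifications of $f$, and take $\psi=\Div f_j$. The resulting functions $w_j'$ are bounded in $\cY$. By compactness and uniqueness they converge to $\varphi$, uniformly and weakly in $L^2H^1$. Both sides of \eqref{eq:P} pass to this limit as distributions, which proves the claim.

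\medskip\noindent\emph{Step 3: $W$ is constant.}
Put $w=\iota\varphi$. Apply \eqref{eq:P} to $x_\alpha\varphi$, and subtract $x_\alpha$ times \eqref{eq:P}. We have $J_\beta(x_\alpha w)=x_\alpha J_\beta(w)+\bA_{\beta\alpha}w$, and $\Gamma\bA_{\beta\alpha}w=0$ by Lemma \ref{lem:geo}(a). The result is
\begin{equation}\label{eq:one}
\Gamma J_\alpha(w)=(\partial_\beta\Gamma)\bA_{\beta\alpha}w .
\end{equation}

We now compute the left side in a second way. Let $h$ be a polynomial and put $\hat h(z)=h(A(z))$. Let $\nu\perp W_K(z)$ and $e,\xi\in W_K(z)$ be eigenvectors of $A(z)$, with eigenvalues $\mu_\nu,\mu_e,\mu_\xi$. Then
$$
\nu\cdot D\hat h[e]\xi=\frac{h(\mu_\nu)-h(\mu_\xi)}{\mu_\nu-\mu_\xi}\,D^3\Phi(\nu,e,\xi),
$$
where the quotient means $h'(\mu_\nu)$ if the eigenvalues coincide. By \eqref{eq:sym}, the last factor vanishes unless $\mu_e=\mu_\xi$. So the expression is symmetric in $e$ and $\xi$. With \eqref{eq:tan} this gives $\Gamma D\hat h[\partial_\beta u]w=\Gamma D\hat h[w]\partial_\beta u$. Differentiating the identity $\Gamma\hat h(u)w=0$, we find that almost everywhere
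$$
\Gamma\big(\hat h(u)\partial_\beta w+D\hat h(u)[w]\partial_\beta u\big)=-(\partial_\beta\Gamma)\hat h(u)w .
$$
Outside one null set this holds for all polynomials, and so for all smooth $h$. Take $h=g_{\alpha\beta}(X,\cdot)$ and sum over $\beta$:
\begin{equation}\label{eq:two}
\Gamma J_\alpha(w)=-(\partial_\beta\Gamma)\bA_{\alpha\beta}w .
\end{equation}

By \eqref{eq:one} and \eqref{eq:two}, at almost every $X\in\cP$ we have $(\partial_\beta\Gamma)(\bA_{\alpha\beta}+\bA_{\beta\alpha})\xi=0$ for all $\alpha$ and all $\xi\in W(X)$. Let $\xi$ be an eigenvector of $A(u)$ with eigenvalue $\mu$. The matrix $g(X,\mu)+g(X,\mu)^T$ is invertible, so $(\partial_\beta\Gamma)\xi=0$ for every $\beta$. Such eigenvectors span $W(X)$, and hence $\nabla P=0$. Then \eqref{eq:two} and \eqref{eq:P} give $P_t=0$. By continuity $P=P(X_0)=0$ in $\cP$.

Thus $W=W(X_0)$ almost everywhere in $\cP$. (If $m=0$ or $m=N$, this is already the content of Step 1.) By \eqref{eq:tan} and Lemma \ref{lem:geo}(a), both $\nabla u$ and $\bA\nabla u$ take values in $W(X_0)$. So $\nabla u''=0$ and $u''_t=0$ in $\cP$, and the lemma follows.
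\end{proof}

\section{Everywhere regularity under the exhaustion condition}

Fix $n$, $\kappa$ and $M$. Let $\cA$ be the set of limits in $L^2_{loc}(\R^n\times(-\infty,0])$ of solutions $u_j$ of \eqref{eq:main} in $Q_{R_j}(0)$, where $R_j\to\infty$, $|u_j|\le M$, and the coefficients may depend on $j$. By \eqref{eq:cacc} and the Aubin--Lions lemma, every such sequence has a convergent subsequence. The set $\cA$ is compact, and it is stable under parabolic rescaling about any point with $t\le0$.

Call $X$ \emph{regular} for $u\in\cA$ if $E(X,r)<\eps_0$ for some $r$. Regular points form a relatively open set. At a regular point Lemma \ref{lem:eps} applies to $u_j$ for large $j$. So its conclusions hold for $u$, all points of $Q_{r/8}(X)$ are regular, and by Lemma \ref{lem:lim} $u$ solves a system \eqref{eq:lim} there. We record two more properties.

\begin{enumerate}
\item[(i)] \emph{The set of points that are not regular has zero $n$-dimensional Hausdorff measure in $\R^{n+1}$.} Indeed, $u_t=\Div J$ with $J,\nabla u\in L^2_{loc}$. By \eqref{eq:poin} and the usual covering argument the parabolic $n$-dimensional measure is zero, and it dominates the Euclidean one.
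\item[(ii)] \emph{If $u$ is not constant, then for each $X$ we have $E(X,r)\ge\eps_0$ for all large $r$.} Otherwise Lemma \ref{lem:eps} makes $u$ constant before the time of $X$. Then $E(0,r)\to0$ as $r\to\infty$, and the same lemma makes $u$ constant.
\end{enumerate}

\begin{theorem}[Liouville theorem]\label{thm:liou}
Under the exhaustion condition, every $u\in\cA$ is constant.
\end{theorem}

\begin{proof}
Suppose not. Choose an invariant region $K$ of least dimension that contains the values of some nonconstant $u\in\cA$. Let $S$ be the closure of the set of values of $u$ at regular points. We may assume that $K=[S]$. By \eqref{eq:exh} there are regular points $X_i$ such that $u(X_i)$ tends to a point $z$ of the relative boundary of $K$.

We have $E(X_i,r)\to0$ as $r\to0$. By (ii) there is $r_i$ with $E(X_i,r_i)=\eps_0/2$. Rescale $Q_{r_i}(X_i)$ to $Q$ and pass to a limit $v\in\cA$. Then $v$ takes values in $K$ and has $E(0,1)=\eps_0/2$. So $v$ is not constant and the origin is regular. The uniform H\"older bound gives $v(0)=z$.

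Among the regular points of $v$, choose $X_0$ to minimize $\dim W_K(v(X))$, and put $z_0=v(X_0)$. Then $\dim W_K(z_0)\le\dim W_K(z)<\dim K$. Let
$$
Z=\{X\text{ regular}:\ v(X)\in z_0+W_K(z_0)\}.
$$
This set is closed in the regular set. If $X\in Z$, every normal to $K$ at $z_0$ is also a normal at $v(X)$. So $W_K(v(X))\subset W_K(z_0)$, and equality holds by minimality. Lemma \ref{lem:key} shows that $Z$ contains a backward paraboloid at each of its points.

By (i) and radial projection, almost every ray from $X_0$ into $\{t<t_0\}$ consists of regular points. A backward paraboloid at a point of such a ray contains a further segment of the ray. Hence the whole ray lies in $Z$, and $v\in z_0+W_K(z_0)$ almost everywhere in $\{t<t_0\}$.

Choose $\nu\in N_K(z_0)$ such that $y\mapsto\nu\cdot y$ is not constant on $K$. For $t<t_0$, the function $v$ takes values in the face exposed by $\nu$, which is an invariant region of smaller dimension. By (ii), $v$ is not constant there. After a translation in time, this contradicts the choice of $K$.
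\end{proof}

\begin{theorem}[H\"older estimate]\label{thm:reg}
Assume the exhaustion condition. There are $\theta>0$ and $C$, depending only on $n$, $\kappa$, $M$ and $\Phi$, such that every solution of \eqref{eq:main} in $Q_R(X)$ with $|u|\le M$ satisfies
$$
[u]_{C^\gamma(Q_{\theta R/8}(X))}\le CR^{-\gamma}.
$$
\end{theorem}

\begin{proof}
There is $\theta\in(0,1)$ such that $E(X,\theta R)<\eps_0$ for all such solutions. Otherwise, rescaling counterexamples with $\theta\to0$ would give an element of $\cA$ with $E(0,1)\ge\eps_0$, contrary to Theorem \ref{thm:liou}. Now apply Lemma \ref{lem:eps}.
\end{proof}

This proves (3)$\Rightarrow$(1) in Theorem \ref{thm:main}. The implication (1)$\Rightarrow$(2) is trivial.

\section{Singular solutions}

In this section $n=2$ and $a$ is scalar. The next theorem gives (2)$\Rightarrow$(3).

\begin{theorem}[Finite time discontinuity]\label{thm:sing}
Suppose that the exhaustion condition fails. Then there are $t_*>0$, a scalar coefficient with $1\le a\le C$, and a locally bounded weak solution $u$ of \eqref{eq:main} on $\R^2\times(0,\infty)$ with smooth initial data, such that $a$ and $u$ are smooth away from $(0,t_*)$ and $u$ has no limit at that point.
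\end{theorem}

By \eqref{eq:exh}, there is a compact set $S$ with at least two points that lies in the relative interior of $K=[S]$. After translations we may assume that $0\in K$ and $F(0)=0$.

Solutions on the whole plane will belong to $V$, so they are continuous in time with values in $L^2$. Let $\omega(x)=\min\{1,(3/|x|)^4\}$ and $\cH=L^2(\R^2,\omega\,dx)$. Suppose that $a\le1$ outside $B_3$. We have $|\nabla\omega|\le2\omega$, and $\nabla\omega=0$ in $B_3$. So testing with $\omega u$ gives
\begin{equation}\label{eq:weight}
\norm{u(t)}_\cH^2+\lambda\int_0^t\!\!\int\omega a|\nabla u|^2\le e^{C_0t}\norm{u(0)}_\cH^2,\qquad C_0=C_0(\lambda,\Lambda).
\end{equation}

We begin with two facts about smooth coefficients. The second combines the $H^2$ estimate of \cite{Tr} with an improvement of integrability, in the spirit of \cite{NS}.

\begin{lemma}[Smooth coefficients]\label{lem:smooth}
Let $a$ be smooth and positive.
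\begin{enumerate}
\item[(a)] If $a$ is constant outside a compact set, then for initial data in $L^2(\R^2;K)$ there is a solution with values in $K$.
\item[(b)] Every weak solution in $\Omega=B_1\times(-1,1)$ is smooth, and $|u(0)|\le C\norm u_{L^2(\Omega)}$. The constant depends only on $\lambda$, $\Lambda$, $\inf a$ and $\norm a_{C^1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) On the lattice $h\mathbb Z^2$ solve
$$
\dot u_i=h^{-2}\sum_{l\sim i}a_{il}(t)\big(F(u_l)-F(u_i)\big),
$$
where $a_{il}$ is the value of $a$ at the midpoint of the edge and the initial values are cell averages. The right side is Lipschitz on $\ell^2$. Put $e_i=u_i-\pi(u_i)$. By \eqref{eq:inv}, the right side evaluated at $\pi(u)$ has nonpositive inner product with $e$. So $\frac d{dt}\sum|e_i|^2\le C_h\sum|e_i|^2$, and $e=0$. Multiplying the equation by $u_i$ bounds the discrete $V$ norm uniformly in $h$. The equation then bounds the time derivative in the discrete $L^2H^{-1}$ norm. Hence a subsequence of the interpolants converges in $L^2_{loc}$ to a weak solution.

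(b) Put $v=F(u)$. Denote Steklov averages by a subscript $h$, and let $J=(a\nabla v)_h$. Then
$$
(u_h)_t=\Div J,\qquad(u_h)_t\cdot(v_h)_t\ge\Lambda^{-1}|(v_h)_t|^2,\qquad J_t=a\nabla(v_h)_t+O(|\nabla v(\cdot,t+h)|).
$$
Test with $\zeta^2(v_h)_t$, where $\zeta\in C_c^\infty(\Omega)$, and integrate the term $\zeta^2\partial_t|J|^2/2a$ by parts. This bounds $v_t$, and then $\nabla^2v$, in $L^2_{loc}$. Since $n=2$, it also bounds $v$ and $\nabla v$ in $L^4_{loc}$.

Put $B=(aA(u))^{-1}$. Then $w=\zeta v$ satisfies
$$
w_t-\lambda\Delta w=(I-\lambda B)w_t+f,\qquad\norm{I-\lambda B}_\infty<1,
$$
where $f$ has compact support and $\norm f_4\le C\norm u_{L^2(\Omega)}$. The operator $\partial_t(\partial_t-\lambda\Delta)^{-1}$ has norm $1$ on $L^2$ and is bounded on $L^4$. By interpolation its norm on $L^p$ tends to $1$ as $p\downarrow2$. A Neumann series now bounds $w$ in $W^{2,1}_p$ for some $p>2$. For $n=2$ this space embeds in a H\"older space. Schauder theory gives smoothness.
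\end{proof}

Next we describe the idealized operations that $a$ can imitate. A \textbf{move} is given by a connected Lipschitz domain $D\subset B_2$, a duration $\tau$, and a measurable function $b(x)$ on $D$ bounded between positive constants. It leaves a function unchanged outside $D$. Inside $D$ it replaces the function by the solution at time $\tau$ of the Neumann problem for $u_t=\Div(b\nabla F(u))$. This problem has a weak solution by Galerkin's method. It has only one, as we see by testing the difference of two solutions with $\int_t^\tau(F(u_1)-F(u_2))\,ds$.

\begin{lemma}[Moves can be imitated]\label{lem:move}
Moves are continuous on $L^2$ and preserve the class of functions with values in $K$.

Let $\cT$ be a finite composition of moves, of total duration $\tau$. Suppose that the first has $D=B_2$ and the others have $D\subset B_1$. Then there are nonnegative $\varphi_j\in C_c^\infty(B_3\times(0,\tau))$ with the following property. If $u_j$ is a solution with $a_j=1/j+\varphi_j$, and $u_j(0)\rightharpoonup u_0$ in $\cH$, then $u_j(\tau)\to\cT u_0$ in $L^2(B_1)$.
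\end{lemma}

\begin{proof}
Consider a single move. Choose uniformly bounded nonnegative $\varphi_j\in C_c^\infty(D\times(0,\tau))$ that tend to $b$ almost everywhere, and such that on each compact set $\varphi_j\ge\inf b$ for large $j$. By \eqref{eq:weight} and the Aubin--Lions lemma, along a subsequence $u_j(t)\rightharpoonup u(t)$ for every $t$, and $u_j\to u$ in $L^2(0,\tau;L^2_{loc}(D))$. Since $\sqrt{a_j}\,\nabla u_j$ is bounded in $L^2_{loc}$, the fluxes converge weakly to $1_Db\nabla F(u)$. So $u$ is the evolution prescribed by the move. Together with Lemma \ref{lem:smooth}(a), this shows that moves preserve $K$.

Fix $0\le\zeta\in C_c^\infty(B_2)$ with $\zeta=1$ on $B_1$. We have
$$
\frac12\int\zeta|u_j|^2\,\Big|_s^\tau=-\int_s^\tau\!\!\int\zeta a_j\nabla u_j\cdot A(u_j)\nabla u_j-\int_s^\tau\!\!\int a_j\,\partial_\alpha\zeta\;u_j\cdot\partial_\alpha F(u_j),
$$
and $u$ satisfies the same identity with $1_Db$ in place of $a_j$. The first integral on the right is lower semicontinuous. The second converges: if $D=B_2$, because $u_j$ converges strongly, and if $D\subset B_1$, because $a_j=1/j$ wherever $\nabla\zeta\ne0$. So if $\sqrt\zeta\,u_j(s)$ converges strongly in $L^2$, then so does $\sqrt\zeta\,u_j(\tau)$.

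For the first move, a subsequence converges strongly at almost every $s$. For each later move we take $s$ to be its starting time. Concatenating the $\varphi_j$ proves the second assertion. The same argument on $D$, with $a_j=b$ and $\zeta=1$, proves that moves are continuous.
\end{proof}

The next lemma is where invariant regions arise. Write $C(h)$ for the closed convex hull of the essential range of $h$.

\begin{lemma}[Reachable states]\label{lem:reach}
Let $h\in L^2(B_1;\R^N)$. Let $\cR$ be the closure in $L^2(B_1)$ of the set of functions $x\mapsto(\cT h)(\rho x)$, where $0<\rho\le1$ and $\cT$ is a finite composition of moves in $B_1$. Then $\cR$ contains every $L^2$ function with values in $[C(h)]$.
\end{lemma}

\begin{proof}
By continuity and scaling, $\cR$ is stable under moves in $B_1$ and under the dilations $k\mapsto k(\rho\,\cdot)$. As $\tau\to\infty$, a move converges to the operation of averaging over $D$. Every set of positive measure in $B_1$ is a limit in measure of connected Lipschitz domains, namely finite unions of squares joined by thin corridors. So $\cR$ is stable under averaging over any set of positive measure.

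\medskip\noindent\emph{Step 1: if $k\in\cR$, then $L^2(B_1;C(k))\subset\cR$.}
It suffices to approximate a simple function $\sum z_i1_{G_i}$, where $z_i\in C(k)$ and the $G_i$ partition $B_1$. Each $z_i$ is arbitrarily close to the mean of $k$ over a set $O_i$ of positive measure. To build $O_i$, take small pieces, in suitable proportions, of sets on which $k$ is nearly constant. We can make the $O_i$ disjoint and keep them away from the origin. Now average over each $O_i\cup\rho G_i$, dilate by $\rho$, and let $\rho\to0$.

\medskip\noindent\emph{Step 2: a maximal set.}
By Zorn's lemma there is a maximal closed convex set $C\supset C(h)$ with $L^2(B_1;C)\subset\cR$. Let $D=(-\frac12,\frac12)^2$. Every move on $D$ preserves $L^2(D;C)$. Indeed, extend the data to $k\in L^2(B_1;C)$ in such a way that the values outside $D$ already have closed convex hull $C$. After the move we have $k'\in\cR$ with $C(k')\supset C$. Step 1 and maximality give $C(k')=C$.

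\medskip\noindent\emph{Step 3: $C$ is an invariant region.}
Let $z,p\in C$. On $D$ take the data $z$ for $x_1<0$ and $p$ for $x_1>0$. Take $b=2\eps$ in the strip $|x_1|<\eps$, and $b=1/\eps$ in the two remaining chambers. Let $y_\eps(t)$ and $\tilde y_\eps(t)$ be the means of the solution over the left and right chambers. They lie in $C$ by Step 2.

By the energy estimate, in each chamber the solution differs from its mean by $O(\sqrt\eps)$ in $L^2H^1$. Test with the function $\chi(x_1)$ that is $1$ in the left chamber, $0$ in the right one, and linear between. This gives
$$
\frac d{dt}\int_D\chi u=\int_{-1/2}^{1/2}\big(F(u(\eps,x_2,t))-F(u(-\eps,x_2,t))\big)\,dx_2 .
$$
Also $\int_D\chi u=\frac12y_\eps+O(\sqrt\eps)$, and $\int_Du$ is constant. By the trace inequality and Gronwall's lemma, $(y_\eps,\tilde y_\eps)$ converges to the solution of
$$
\dot y=2\big(F(\tilde y)-F(y)\big)=-\dot{\tilde y},\qquad y(0)=z,\quad\tilde y(0)=p .
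$$
Since $y(t)\in C$, we get $F(p)-F(z)\in T_C(z)$. So $C$ is invariant and contains $[C(h)]$.
\end{proof}

We now choose the configuration that will reproduce itself. Pick $p_1,\dots,p_m\in K$ whose convex hull contains a neighborhood of $S$ in the affine hull of $K$. Pick disjoint discs $D_i\subset B_1$, and put $f=\sum p_i1_{D_i}$. Fix $\delta>0$ so small that
\begin{equation}\label{eq:room}
h\in L^2(B_1;K),\quad\norm{h-f}_{L^2(B_1)}\le2\delta\qquad\Longrightarrow\qquad S\subset C(h).
\end{equation}
This is possible because the means of $h$ over the $D_i$ lie in $K$ and are close to the $p_i$. Let
$$
\cB=\{h\in\cH:\ h\in K\text{ almost everywhere},\ \norm{h-f}_\cH\le\delta\}.
$$
This set is compact and metrizable in the weak topology.

\begin{lemma}[Return at a smaller scale]\label{lem:return}
There is a finite list of triples $(\varphi,\tau,\rho)$, with $0<\tau\le1$, $0<\rho\le\frac12$ and $0\le\varphi\in C_c^\infty(B_3\times(0,\tau))$, that has the following property. For each $u_0\in\cB\cap L^2$ there are a triple on the list and a solution with $a=1+\varphi$ and $u(0)=u_0$, such that $u(\rho\,\cdot,\tau)\in\cB$.
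\end{lemma}

\begin{proof}
Fix $u_0\in\cB$. First apply a move on $B_2$, so short that the result $h$ satisfies the hypothesis of \eqref{eq:room}. Then $[C(h)]\supset[S]=K$. Let $\eps>0$ and put $p_0=0$. By Lemma \ref{lem:reach}, further moves in $B_1$ produce a function whose means over certain disjoint discs $O_0,\dots,O_m\subset B_1$ are within $\eps$ of $p_0,\dots,p_m$. We can take $O_0=B_\sigma$ to be centered at the origin.

Average over $O_0$, and then over $O_i\cup\rho D_i$ for $i=1,\dots,m$. For all small $\rho$, the result $k$ satisfies $|k(\rho x)-f(x)|\le2\eps$ for $|x|<\sigma/\rho$. Since $\omega$ is integrable, a suitable $\eps$, independent of $\rho$, gives
\begin{equation}\label{eq:inner}
\int_{|x|<\sigma/\rho}|k(\rho x)-f(x)|^2\omega\,dx<\delta^2/2 .
\end{equation}
By \eqref{eq:weight}, any solution with $a=1$ outside $B_3$ and with data in $\cB$ satisfies, for $t\le1$,
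\begin{equation}\label{eq:outer}
\int_{|x|>\sigma/\rho}|u(\rho x,t)|^2\omega\,dx\le C\rho^2\sigma^{-4}\norm{u(t)}_\cH^2\le C'\rho^2\sigma^{-4}.
\end{equation}
The constant $C'$ does not depend on $a$. Fix $\rho\le\sigma/2$ so small that the right side is below $\delta^2/2$. Then approximate the averaging operations by moves. We obtain a composition $\cT$, of some duration $\tau'$, such that $k=\cT u_0$ satisfies \eqref{eq:inner}.

Let $\varphi_j$ be given by Lemma \ref{lem:move}. There are $j\ge\tau'$ and a weak neighborhood of $u_0$ in $\cB$ such that every solution with coefficient $1/j+\varphi_j$ starting in that neighborhood satisfies \eqref{eq:inner} at time $\tau'$. Otherwise we could choose a sequence of counterexamples that contradicts Lemma \ref{lem:move}. Speeding up time by the factor $j$ changes the coefficient to $1+j\varphi_j(x,jt)$ and the duration to $\tau=\tau'/j\le1$. By \eqref{eq:inner} and \eqref{eq:outer}, $\norm{u(\rho\,\cdot,\tau)-f}_\cH\le\delta$. By Lemma \ref{lem:smooth}(a), we can choose the solution with values in $K$. Finitely many of these neighborhoods cover $\cB$.
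\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
Start from a mollification of $f$ that lies in $\cB$, and put $r_0=1$, $t_0=0$. Suppose that $u(r_k\,\cdot,t_k)\in\cB$. Apply Lemma \ref{lem:return} at scale $r_k$, with the triple $(\varphi^k,\tau_k,\rho_k)$ that it provides. Put
$$
r_{k+1}=\rho_kr_k,\qquad t_{k+1}=t_k+\tau_kr_k^2,\qquad t_*=\lim t_k,
$$
and
$$
a(x,t)=1+\sum_k\varphi^k\Big(\frac x{r_k},\frac{t-t_k}{r_k^2}\Big).
$$
The terms have disjoint supports and come from a finite list. So $1\le a\le C$, and
$$
cr_k\le r_{k+1}\le r_k/2,\qquad cr_k^2\le t_*-t_k\le2r_k^2 .
$$
By the energy estimate, the pieces form a solution in $V(\R^2\times(0,t_*))$. We continue it past $t_*$ with $a=1$. By Lemma \ref{lem:smooth}(b), it is smooth away from $(0,t_*)$.

To see that $u$ is bounded, let $d=|x|+|t-t_*|^{1/2}$ be small and positive, and put
$$
\Omega=B_{d/4}(x)\times(t-d^2/16,\,t+d^2/16).
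$$
On $\Omega$ we have $d|\nabla a|+d^2|a_t|\le C$. There is also $k$ with $r_k\le Cd$ and $\Omega\subset B_{r_k}\times(t_k,t_k+3r_k^2)$. For $t\ge t_k$ the coefficient equals $1$ outside $B_{3r_k}$. So \eqref{eq:weight}, applied at scale $r_k$, gives $\iint_\Omega|u|^2\le C|\Omega|$. Lemma \ref{lem:smooth}(b) now gives $|u(x,t)|\le C$.

Finally, by \eqref{eq:room}, the oscillation of $u(\cdot,t_k)$ on $B_{r_k}$ is at least $\operatorname{diam}S>0$ for every $k$. So $u$ has no limit at $(0,t_*)$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Entropies and examples}

It remains to test the exhaustion condition on the potentials from the introduction.

\begin{proof}[Proof of Corollary \ref{cor:yes}]
Let $S$ be compact with at least two points. It suffices to find an invariant region $K\supset S$ and a linear function that is not constant on $S$ and attains its maximum over $K$ at a point of $S$. That point then lies on the relative boundary of $[S]$, which gives \eqref{eq:exh}.

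(a) Let $K=\{\eta\le\max_S\eta\}$. This is a smooth, compact, strictly convex body. Let $\nu$ be its unit normal at $z$, and let $z'$ maximize $\nu\cdot F$ over $K$. Then $A(z')\nu$ is a nonzero outer normal at $z'$, so it is an eigenvector of $A(z')$. Hence $\nu$ is itself an outer normal at $z'$, and $z'=z$. This proves \eqref{eq:inv}. The normal at a point of $S\cap\partial K$ gives the linear function.

(b) Here $F(Z)=\phi'(Z)$. The eigenvalues of $A$ are divided differences of $\phi'$, so $\lambda I\le A\le\Lambda I$. Let $L$ be the span of those vectors that are eigenvectors of every $Z\in S$ with an eigenvalue independent of $Z$. On $L\oplus L^\perp$ each $Z\in S$ has the form $Z_0\oplus Z'$ with $Z_0$ fixed. We have $L^\perp\ne0$, because $S$ has two points.

Let $c$ be the largest eigenvalue of any of the matrices $Z'$, and let $\xi\in L^\perp$ be a corresponding unit eigenvector. Put
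$$
K=\{Z_0\oplus Z':\ Z'\le cI\}.
$$
If $\nu$ is normal to $K$ at $Z$, its block $\nu'$ is nonnegative and supported on $\ker(Z'-c)$. Since $\phi'$ is increasing, for every $P\in K$
$$
\tr\big(\nu'\phi'(P')\big)\le\phi'(c)\tr\nu'=\tr\big(\nu'\phi'(Z')\big).
$$
So $K$ is invariant. The function $Z\mapsto\xi^*Z\xi$ has maximum $c$ on $K$, and attains it on $S$. If it were constant on $S$, then $Z\xi=c\xi$ for all $Z\in S$, contrary to $\xi\in L^\perp$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:no}]
Assume the exhaustion condition, and apply \eqref{eq:exh} to small closed balls $S$. Each of them meets $\partial[S]$, and $[S]$ has interior points. So the Alexandrov points of invariant regions with interior are dense in $\R^N$.

(a) Work in a small ball in $\Omega$, where $A$ has smooth unit eigenvector fields $e_1,\dots,e_N$. At an Alexandrov point the normal is one of the vectors $\pm e_i$. The same field gives the normal at all nearby boundary points where the normal is unique. So $\pm De_i$ is symmetric and nonnegative on $e_i^\perp$ at that point. The $2N$ closed sets defined by this property therefore cover the ball, and the union of their interiors is dense. In each interior, Frobenius' theorem gives a local function whose gradient is a positive multiple of $\pm e_i$. Its level surfaces have nonnegative second fundamental form.

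(b) By density and the proof of Lemma \ref{lem:geo}(c), at every point there is a unit eigenvector $\nu$ such that \eqref{eq:sym} holds for all $e,\xi\perp\nu$. If the eigenvalues are simple, then $\nu=\pm e_i$ for some $i$. It follows that $D^3\Phi(e_i,e_j,e_k)=0$ whenever $i,j,k$ are distinct, which contradicts the hypothesis. That hypothesis is an open and dense condition on the third-order Taylor polynomial of $\Phi$ at one point. It can be achieved by an arbitrarily small smooth perturbation with compact support.

(c) Near the origin $A(z)\xi=\xi+2\bar z\bar\xi$. So $\nu$ is an eigenvector exactly when $z\nu^2$ is real. Let $S$ be a small closed disc centered at $0$. Then $\partial[S]$ has an arc near $S$. Traverse this arc counterclockwise. Since $[S]$ is convex and $0$ is an interior point, $\arg z$ increases strictly and $\arg\nu$ does not decrease. But $\arg z+2\arg\nu\in\pi\mathbb Z$ at every point of the arc that has a unique normal, which is impossible.
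\end{proof}

\end{document}
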